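# Local Asymptotic Normality for the Spectrum of a Noisy Rectangular Matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $p\times q$ matrix $A$ of arbitrary rank, with unknown singular vectors, is observed once in Gaussian noise. We determine how much information the observation carries on the singular values of $A$ when $q/p$ converges and the signal has the same order as the noise, at any signal-to-noise ratio. Under a non-degeneracy condition on the limiting spectrum, the model is locally asymptotically normal. The limit experiment amounts to observing the argument of the characteristic polynomial of $A^TA/p$, plus a Gaussian free field, outside an explicit planar domain. This gives the exact power envelope for detecting a weak component hidden in a full-rank signal. It also shows that the Hermite estimators of even Schatten norms are efficient, and it locates a sharp transition for the parametric estimation of the nuclear norm. The proofs rest on a non-asymptotic information inequality that involves no spherical integral.

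## 1. Introduction

The singular values of a data matrix are routinely used to judge the complexity of the signal behind it. They enter rank tests, effective rank indices and the tuning of spectral methods. When the signal has many components, its singular values are mixed with those of the noise, and it is no longer clear what the best use of the data is.

We study this question in the model
$$Y=A+E, \tag{1}$$
where $A$ is an unknown $p\times q$ matrix, $p\ge q$, and $E$ has independent standard normal entries. Nothing is assumed about the singular vectors of $A$, so inference on its spectrum reduces by invariance to the singular values of $Y$.

### 1.1 From rates to likelihoods

Thépaut and Verzelen [18] studied worst-case rates in this model. They showed that even Schatten norms can be estimated with error $(pq)^{1/4}$, whereas the nuclear norm requires an error of order at least $q(pq)^{1/4}/\log q$.

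Such rates leave open the questions that classical theory answers in regular models. For a given signal, which functionals can be estimated at the parametric rate, and with what variance? Which pairs of spectra can be told apart, and by what test?

The answers depend on the likelihood of the singular values, which is an integral over two orthogonal groups. This obstacle is pointed out in [18, Section 4.3]. The logarithm of the integral has order $p^2$, and it is needed to precision $o(1)$.

### 1.2 Our Contribution

Our first result is an information inequality, valid for all $p$, $q$ and $A$ (Theorem 2.1). It adds to the Cramér–Rao bound one term for each cycle of matrix entries. Invariance forces all these terms to be those of a single linear spectral statistic.

Our main result is the local asymptotic normality of the singular values of $Y$ (Theorem 3.3). Write $\lambda_k$ and $\lambda_k'$ for the eigenvalues of $A^TA/p$ and $A'^TA'/p$. For local alternatives $A'$, the log-likelihood ratio is asymptotically a linear spectral statistic with law $\mathcal N(-I/2,I)$, where
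$$I=\frac1{4\pi}\inf\Big\{\int_{\mathbb C}|\nabla H|^2:\ H(w)=\sum_k\arg\frac{w-\lambda_k'}{w-\lambda_k}\ \text{ for } w\notin D\Big\}.$$
Here $D$ is an explicit domain that surrounds the spectrum. The alternatives may displace all the singular values slightly, or a few of them by a macroscopic amount.

We draw three consequences.

- Linear spectral statistics give asymptotically most powerful tests. The boundary of $D$ is the detection threshold for a spike over a general bulk (Corollary 3.4).
- We compute the local minimax risk of spectral functionals with its exact constant. The estimators of even Schatten norms from [18] attain it. A functional can be estimated at the parametric rate only if it is holomorphic in $D$ (Theorem 4.1).
- The nuclear norm can be estimated locally with error $O(\sqrt p)$ when $0$ lies outside $\overline D$, and cannot when $0\in D$ (Corollary 4.2).

### 1.3 Related Literature

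**Likelihood ratios in spiked models.** Onatski, Moreira and Hallin [15] and Johnstone and Onatski [13] obtained Gaussian limits for the likelihood ratio of a weak spike. Their null hypothesis is isotropic, which corresponds to $A=0$ here. For covariance matrices with a general bulk, Dobriban [8] derived the best test *among* linear spectral statistics. We are not aware of an earlier proof, in either model, that such tests are optimal among all tests over a general bulk. Expanding a likelihood along cycles goes back to Aizenman, Lebowitz and Ruelle [1], and was used for spiked matrices by Banerjee and Ma [2].

**Estimation of spectral functionals.** Consistent estimators in proportional dimension were developed by Mestre [14] and by Vallet, Loubaton and Mestre [19]. Tarrago [17] gave error bounds for spectral deconvolution. A central limit theorem for linear statistics in model (1) is due to Banna, Najim and Yao [3]. These works do not provide efficiency bounds.

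**Spherical integrals.** The order $p^2$ of their logarithm was found by Guionnet and Zeitouni [12], and by Guionnet and Huang [11] in the rectangular case. Pourkamali and Macris [16] relate it to the mutual information of model (1). Theorem 3.3 describes ratios of these integrals to order one, with no restriction to small signals.

**Free convolution.** The map $\Phi_t$ below comes from the equation of Dozier and Silverstein [9]. Its role in locating outliers is described by Capitaine [7]. The domain $D$ is a rectangular analogue of the domain of Biane [5]. Gaussian free fields are known to describe spectral fluctuations [6]. We use these works as a guide and prove what we need.

### 1.4 Notation

Set $B=A/\sqrt p$ and $X=Y/\sqrt p$. We write $\sigma_k$ for the singular values of $B$ and $\lambda_k=\sigma_k^2$. For a function $f$, let $L_f(B)=\sum_{k\le q}f(\lambda_k)$. Thus $\|A\|_s^s=p^{s/2}L_f(B)$ when $f(x)=x^{s/2}$. The Frobenius and operator norms are $\|\cdot\|_2$ and $\|\cdot\|_\infty$.

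For a real polynomial $f$, let $U_f=(e^{-\Delta/2p}L_f)(X)$, where $\Delta$ is the Laplacian on $\mathbb R^{p\times q}$. This is the unbiased estimator of $L_f(B)$. For $f(x)=x^k$, it is $p^{-k}$ times the estimator $U_k$ of [18].

A *spectral statistic* is a function of the singular values of $Y$, and $\mathbb P_A$ is the law of these singular values. In computing this law we take $B$ diagonal, with $B_{kk}=\sigma_k$.

Section 2 states the information inequality. Sections 3 and 4 treat the likelihood and estimation. Section 5 discusses limitations, and Section 6 contains the proofs.

## 2. An Information Inequality

Call each $k\le p$ a *site*. Its *ports* are row $k$ and, if $k\le q$, column $k$. The *type* of a port is row or column. Let
$$\mathcal B=\begin{pmatrix}0&B\\B^T&0\end{pmatrix},\qquad G(z)=(z-\mathcal B)^{-1}.$$
These matrices are indexed by ports and are block diagonal over sites. The block of $G$ is $(z^2-\lambda_k)^{-1}\begin{pmatrix}z&\sigma_k\\ \sigma_k&z\end{pmatrix}$ for $k\le q$, and $1/z$ for $k>q$.

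A *path* of length $j$ is a sequence of ports $(a_1,b_1,\dots,a_j,b_j)$ such that:

- $a_i$ and $b_i$ belong to the same site, and may be equal;
- the $j$ sites are distinct;
- $b_i$ and $a_{i+1}$ have opposite types for $i<j$.

It is a *cycle* if $b_j$ and $a_{j+1}:=a_1$ also have opposite types. Each pair $\{b_i,a_{i+1}\}$ of a cycle $C$ then designates an entry of a $p\times q$ matrix. We write $\partial_C$ for the mixed derivative in these $j$ entries, and $\mathcal C_j$ for the set of cycles of length $j$.

**Theorem 2.1.** *Let $T$ be a spectral statistic with finite variance under $\mathbb P_A$, and set $F(B')=\mathbb E_{A'}T$. There is a polynomial $f$ such that, for every cycle $C$,*
$$\partial_CF(B)=\partial_CL_f(B)=\frac1{2\pi i}\oint 2zf'(z^2)\prod_iG_{a_ib_i}(z)\,dz, \tag{2}$$
*where the integral is over a large circle. In particular $\partial F/\partial\sigma_k=2\sigma_kf'(\lambda_k)$. Moreover,*
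$$\operatorname{Var}_A(T)\ \ge\ \sum_{j=1}^{p}\frac1{2jp^j}\sum_{C\in\mathcal C_j}\big(\partial_CL_f(B)\big)^2. \tag{3}$$

**Remark.** The term $j=1$ is the Cramér–Rao bound of model (1), and the others are terms of Bhattacharyya's bound [4]. The new point is (2). When the $\sigma_k$ are distinct and positive, it expresses these higher derivatives of $F$ as divided differences of its *first* derivatives. So (3) bounds the Fisher information of the singular values from above.

## 3. The Limit Experiment

### 3.1 Setting

Consider a sequence $A=A_n$ with $q\to\infty$ and $q/p\to\gamma\in(0,1]$. Suppose that $q^{-1}\sum_k\delta_{\lambda_k}$ converges weakly to a compactly supported measure $\mu$ such that
$$\gamma\int\frac{x+\theta}{(x-\theta)^2}\,\mu(dx)>1\qquad\text{for all }\theta\in\operatorname{supp}\mu. \tag{A}$$
The integrand is $+\infty$ at $x=\theta$. Condition (A) holds for every finite mixture of atoms and of densities bounded below on intervals. It also allows square-root edges away from zero. For these examples it puts no restriction on the strength of the signal.

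For $w,w'\notin\operatorname{supp}\mu$ and $j=0,1$, define
$$m_j=\gamma\int\frac{x^j\,\mu(dx)}{(w-x)(w'-x)},\qquad M(w,w')=\begin{pmatrix}m_1&m_0\\ ww'm_0+1-\gamma&m_1\end{pmatrix}.$$
Let $\varrho(w)=m_1+\sqrt{m_0(|w|^2m_0+1-\gamma)}$ be the larger eigenvalue of $M(w,\bar w)$. Set
$$D=\operatorname{supp}\mu\ \cup\ \{w\in\mathbb C:\varrho(w)>1\}.$$
This is a bounded open set.

Fix a finite union $K\subset D\cap[0,\infty)$ of disjoint compact intervals, each meeting $\operatorname{supp}\mu$. We require $K$ to be a neighborhood of $\operatorname{supp}\mu$ in $[0,\infty)$, and to contain $0$ only if $\operatorname{supp}\mu$ does. We assume that all the $\lambda_k$ lie in $K$.

The local neighborhood $\mathcal N_n(r)$ consists of the matrices $A'$ such that $\sum_k|\sigma_k'-\sigma_k|\le r$ and, for every $k$, $\lambda_k'$ lies in the same interval of $K$ as $\lambda_k$. The first condition holds if $\|A'-A\|_2\le r$. It also allows finite-rank perturbations of size $\sqrt p$.

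### 3.2 Variance and information

Let $f$ be holomorphic near $\overline D$, with $f(\bar w)=\overline{f(w)}$. Let $V_f$ equal $\operatorname{Im}f$ on $\overline D$ and be its bounded harmonic extension elsewhere. Set
$$\mathcal K(f,g)=\frac1\pi\int_{\mathbb C}\nabla V_f\cdot\nabla V_g,\qquad \mathcal K(f)=\mathcal K(f,f).$$

**Proposition 3.1.** *For real polynomials $f,g$, we have $\operatorname{Cov}(U_f,U_g)\to\mathcal K(f,g)$ and $U_f-L_f(B)\Rightarrow\mathcal N(0,\mathcal K(f))$. Up to $o_P(1)$, $U_f-L_f(B)$ is a centered linear statistic of the eigenvalues of $X^TX$. These statements only require that $\|B\|_\infty$ be bounded and that the spectral distribution converge to $\mu$.*

This is essentially known [3]. We reprove it in the form that we need.

A finite signed measure $\nu$ on $K$ defines a functional $\ell(f)=\int f'\,d\nu$ and a function $u_\ell(w)=\int(x-w)^{-1}\nu(dx)$. Its *information* is
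$$I(\ell)=\frac1{4\pi}\inf\Big\{\int_{\mathbb C}|\nabla H|^2:\ H\in C^1(\mathbb C),\ H=\operatorname{Im}u_\ell\text{ outside a compact subset of }D\Big\}. \tag{4}$$

**Proposition 3.2.** *We have $I(\ell)=\sup_f\ell(f)^2/\mathcal K(f)$, where the supremum is over non-constant real polynomials.*

### 3.3 Local asymptotic normality

For $A'_n\in\mathcal N_n(r)$, the functional $\ell_n(f)=L_f(B')-L_f(B)$ has the above form, with
$$u_{\ell_n}(w)=\sum_k\log\frac{w-\lambda_k'}{w-\lambda_k}.$$
Let $f_{n,m}$ be the polynomial of degree at most $m$, without constant term, such that $\mathcal K(f_{n,m},g)=\ell_n(g)$ for all $g$ of degree at most $m$.

**Theorem 3.3.** *Let $r>0$ and $A_n'\in\mathcal N_n(r)$. For every $\epsilon>0$,*
$$\lim_{m\to\infty}\limsup_{n\to\infty}\ \mathbb P_{A_n}\Big(\Big|\log\frac{d\mathbb P_{A_n'}}{d\mathbb P_{A_n}}-\big(U_{f_{n,m}}-L_{f_{n,m}}(B)\big)+\frac{I(\ell_n)}2\Big|>\epsilon\Big)=0.$$
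*The two sequences of laws are mutually contiguous. If $I(\ell_n)\to I$, the log-likelihood ratio converges in law to $\mathcal N(-I/2,I)$ under $\mathbb P_{A_n}$.*

**Remark.** Formula (4) is the squared Cameron–Martin norm of the shift $\operatorname{Im}u_\ell$ for a Gaussian free field observed outside $D$. This is the limit experiment described in the abstract.

**Corollary 3.4.**

*(i) Under the assumptions of Theorem 3.3, suppose that $I(\ell_n)\to I$. The best asymptotic power at level $\alpha$ for testing $\mathbb P_{A_n}$ against $\mathbb P_{A_n'}$ is $\mathbb P(Z>z_{1-\alpha}-\sqrt I)$, where $Z$ is standard normal. Tests based on $U_{f_{n,m}}$ approach this power as $m\to\infty$.*

*(ii) If $A_n'$ is obtained by moving one $\lambda_k$ to a fixed $\theta\ge0$ with $\theta\notin\overline D$, then a consistent test exists.*

**Remark.** For $\mu=\delta_0$, the domain $D$ is the disc of radius $\sqrt\gamma$. Moving one eigenvalue from $0$ to $\theta<\sqrt\gamma$ gives $I=-\frac12\log(1-\theta^2/\gamma)$, in agreement with [13].

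## 4. Efficient Estimation of Schatten Norms

Define the local asymptotic minimax risk of $L_f$ by
$$\mathcal R(f)=\lim_{r\to\infty}\liminf_{n\to\infty}\ \inf_{T}\sup_{A'\in\mathcal N_n(r)}\mathbb E_{A'}\big[(T-L_f(B'))^2\big],$$
where $T$ ranges over all functions of $Y$.

**Theorem 4.1.**

*(i) If $f$ is holomorphic near $\overline D$ and $f(\bar w)=\overline{f(w)}$, then $\mathcal R(f)=\mathcal K(f)$. If $f$ is a polynomial, the estimator $U_f$ attains this risk.*

*(ii) If $f$ is $C^1$ in the interior of $K$ and $\mathcal R(f)<\infty$, then $f'$ coincides there with a function that is holomorphic on $D$.*

Thus the estimators of $\|A\|_{2k}^{2k}$ from [18] are optimal in constant at every $\mu$ satisfying (A), even among biased estimators. The Cramér–Rao bound alone cannot show this. For $f(x)=x$, it gives $4\gamma\int x\,d\mu$, whereas $\mathcal K(f)=2\gamma+4\gamma\int x\,d\mu$.

**Corollary 4.2.** *Let $f(x)=x^{s/2}$, where $s>0$ is not an even integer, and set*
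$$\varrho_0=\gamma\int x^{-1}d\mu+\Big(\gamma(1-\gamma)\int x^{-2}d\mu\Big)^{1/2}.$$
*If $\varrho_0<1$, then $\mathcal R(f)=\mathcal K(f)<\infty$. If $\varrho_0>1$, then $\mathcal R(f)=\infty$.*

**Remark.** Suppose that $A$ is square and all its singular values equal $\sqrt{ap}$. The local minimax error for the nuclear norm is then of order $\sqrt p$ if $a>1$, and of larger order if $a<1$. For comparison, the worst-case error is at least of order $p^{3/2}/\log p$ [18].

## 5. Discussion

### 5.1 Scope of the assumptions

Theorem 2.1 requires only Gaussian noise. The asymptotic results also require $\gamma>0$, Condition (A), and a reference spectrum contained in $K$. They do not cover reference signals with outlying singular values, or spikes located exactly on $\partial D$.

### 5.2 Non-polynomial functionals

For non-polynomial $f$, the upper bound in Theorem 4.1 uses the center of the neighborhood, as the definition of $\mathcal R$ permits. We expect suitably centered contour-integral estimators, in the spirit of [14, 19], to attain $\mathcal K(f)$ without this knowledge. We have not proved this.

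### 5.3 Covariance matrices

The identity $\partial_CF=\partial_CL_f$ relies only on invariance. It is natural to ask whether it also yields the optimality of the tests of [8] for covariance matrices.

## 6. Proofs

Let $(W_t)$ be a $p\times q$ Brownian motion whose entries have variance $t/p$, and set $X_t=B+W_t$. Then $X_1$ has the law of $X$. All constants are independent of $n$.

### 6.1 Proof of Theorem 2.1

For a multiset $\alpha$ of entries, let $\alpha!$ be the product of the factorials of the multiplicities. The Hermite expansion of $T$ gives, for $t\le1$,
$$v_T(t):=\operatorname{Var}\mathbb E[T\mid X_t]=\sum_{\alpha\ne\emptyset}\frac{(t/p)^{|\alpha|}}{\alpha!}\big(\partial_\alpha F(B)\big)^2. \tag{5}$$
A multiset $\alpha$ that arises from a cycle of length $j$ arises from exactly $2j/\alpha!$ elements of $\mathcal C_j$. Hence
$$v_T(t)\ge\sum_j\frac{t^j}{2jp^j}\sum_{C\in\mathcal C_j}\big(\partial_CF(B)\big)^2. \tag{6}$$
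It remains to prove (2).

**First equality.** Changing the signs of all ports of one site fixes $B$ and preserves every orthogonally invariant function. So $\partial_\alpha$ of such a function vanishes at $B$ whenever some site is met by exactly one entry of $\alpha$ and that entry is off-diagonal. This applies to every nonempty proper sub-multiset of a cycle.

Suppose that $F$ is an invariant polynomial. Then $F=P(t_1,\dots,t_q)$ with $t_r=\operatorname{tr}(B^TB)^r$. In Faà di Bruno's formula for $\partial_CF$, only the partition with one block survives. Therefore
$$\partial_CF(B)=\sum_r(\partial_rP)\,\partial_Ct_r(B)=\partial_CL_f(B),\qquad f(x)=\sum_r(\partial_rP)\,x^r,$$
where $\partial_rP$ is evaluated at $B$ and does not depend on $C$.

In general $F$ is entire. It is the limit, with all derivatives, of its Taylor polynomials at $0$, which are invariant. The vectors $(\partial_CL_f(B))_C$ form a finite-dimensional, hence closed, space. The first equality follows.

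**Second equality.** Let $\varphi(z)=f(z^2)$, so that $\operatorname{tr}\varphi(\mathcal B)=2L_f(B)+(p-q)f(0)$. Let $H_e$ be the derivative of $\mathcal B$ in the entry $e$. Differentiating the resolvent gives
$$\partial_{e_1}\cdots\partial_{e_j}\operatorname{tr}\varphi(\mathcal B)=\frac1{2\pi i}\oint\varphi'(z)\sum_\pi\operatorname{tr}\big(H_{e_1}G\,H_{e_{\pi(2)}}G\cdots H_{e_{\pi(j)}}G\big)\,dz, \tag{7}$$
where $\pi$ ranges over the permutations of $\{2,\dots,j\}$. Since $G$ is block diagonal, only closed walks on sites contribute. A cycle has two such walks, one in each direction, and each gives $\prod_iG_{a_ib_i}$. This proves (2). ∎

### 6.2 Polynomial statistics

Let $\mathcal W$ be the dilation of a matrix $W$, defined in the same way as $\mathcal B$. A *trace polynomial* is a function
$$\Xi(W)=p\,P(\tau_1,\dots,\tau_r),\qquad\tau_a=p^{-1}\operatorname{tr}(D_1\mathcal WD_2\mathcal W\cdots),$$
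where $P$ is a polynomial and the $D_i$ are deterministic. The degrees, coefficients and norms $\|D_i\|_\infty$ are required to be bounded in $n$. The function $L_f(B+W)$ is an example.

Applying $\Delta$ to a trace produces single traces and products of two traces, and $\langle\nabla\tau_a,\nabla\tau_b\rangle$ is $p^{-2}$ times a sum of traces. Hence $p^{-1}\Delta$ preserves trace polynomials and lowers their degree. It follows that
$$M_t^\Xi=(e^{-t\Delta/2p}\Xi)(W_t)$$
is a martingale given by trace polynomials. We write $M^f$ when $\Xi=L_f(B+\cdot)$, so that $M_t^f=\mathbb E[U_f\mid X_t]$.

The gradient of a trace polynomial is a sum of matrix monomials whose coefficients are polynomials in normalized traces. The moments of $\|W_t\|_\infty$ are bounded. With the Gaussian Poincaré inequality, this gives the following fact.

**Lemma 6.1.** *Let $\zeta,\zeta'$ be gradients of trace polynomials evaluated at $W_t$ and $W_{t'}$, with $t,t'\le1$. Then $\|\zeta\|_\infty$ has bounded moments. The variables $p^{-1}\langle\zeta,\zeta'\rangle$ and $\tau_a(W_t)$ have variance $O(p^{-2})$.*

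The quadratic variation of $M^f$ is $p^{-1}\int_0^t\|\zeta_u\|_2^2\,du$, where $\zeta_u$ is its gradient. By Lemma 6.1 it concentrates around its mean. So $U_f$ is asymptotically normal as soon as its variance converges. Also, $U_f$ is $p$ times a polynomial in the variables $p^{-1}\operatorname{tr}(X^TX)^a$. A first-order Taylor expansion at their means shows that $U_f-\mathbb EU_f$ is a centered linear statistic up to $o_P(1)$.

We now compute the covariance from (5). By (7), $\partial_\alpha L_f(B)$ is bounded, and it vanishes unless $\alpha$ forms a closed walk on sites. Only $O(p^{j-1})$ closed walks of length $j$ repeat a site. Thus the cycles account for (5) up to $O(1/p)$, and the constraint of distinct sites can then be dropped at the same cost.

A cycle has equally many row–row and column–column sites. With $w=z^2$, the product in (2) can therefore be written with one factor per site:

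- $\sigma_k/(w-\lambda_k)$ if $a_i\ne b_i$;
- $1/(w-\lambda_k)$ if both ports are the column;
- $w/(w-\lambda_k)$ if both ports are the row, with $\lambda_k=0$ for $k>q$.

The derivative $\partial_CL_f$ is $\frac{2}{2\pi i}\oint f'(w)\,dw$ applied to this product. Multiplying two such products and summing over $\mathcal C_j$ gives $p^j(\operatorname{tr}M(w,w')^j+o(1))$. Hence $\operatorname{Cov}(M_t^f,M_t^g)$ converges to
$$\mathcal K_t(f,g):=-\frac{2}{(2\pi i)^2}\oint\!\!\oint f'(w)g'(w')\log\det\big(I_2-tM(w,w')\big)\,dw\,dw'. \tag{8}$$

Set $\chi(w)=1+t\gamma\int(w-x)^{-1}\mu(dx)$ and $\Phi_t=w\chi^2+t(1-\gamma)\chi$. The divided differences of $\chi$ and $w\chi$ at $(w,w')$ are $-tm_0$ and $1-tm_1$. Expanding the determinant gives
$$\det\big(I_2-tM(w,w')\big)=\frac{\Phi_t(w)-\Phi_t(w')}{w-w'}. \tag{9}$$
To finish the proof of Proposition 3.1, it remains to show that $\mathcal K_1=\mathcal K$. This is done next.

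### 6.3 The domain, and proof of Proposition 3.2

Let $D_t=\operatorname{supp}\mu\cup\{t\varrho>1\}$, and define $I_t$ by (4) with $D_t$ in place of $D$. We have
$$\varrho(w)\ge\gamma\int\frac{x+|w|}{|w-x|^2}\,\mu(dx),$$
and the right-hand side is lower semicontinuous on $\mathbb C$. By (A), for $t\le 1$ close to $1$, the set $D_t$ is open and contains $K$. Every compact subset of $D$ lies in some $D_t$ with $t<1$. Consequently,
$$I_t(\ell)\downarrow I(\ell)\qquad\text{as }t\uparrow1. \tag{10}$$
Fix such a $t\le 1$ and write $\Phi=\Phi_t$.

**Lemma 6.2.** *The boundary $\partial D_t$ is a finite union of analytic arcs meeting at positive angles. The function $\Phi$ is real on $\partial D_t$ and injective on its part in the open upper half-plane. The set $\mathbb C\setminus\overline{D_t}$ is connected, and every component of $D_t$ meets $\operatorname{supp}\mu$.*

*Proof.* Let $\varrho_-$ be the smaller eigenvalue of $M(w,\bar w)$. It satisfies $\varrho_-<\varrho$ for non-real $w$. By (9),
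$$\operatorname{Im}\Phi(w)=(1-t\varrho)(1-t\varrho_-)\operatorname{Im}w.$$
By Cauchy–Schwarz, the spectral radius of $M(w,w')$ is at most $\sqrt{\varrho(w)\varrho(w')}$. So, by (9), $\Phi$ maps $\Omega_+=\{\operatorname{Im}w>0,\ t\varrho<1\}$ injectively into the upper half-plane.

Near a point of the upper half-plane where $t\varrho=1$, the sets $\Omega_+$ and $D_t$ coincide with $\{\operatorname{Im}\Phi>0\}$ and $\{\operatorname{Im}\Phi<0\}$. Injectivity on $\Omega_+$ then forces $\Phi'\neq0$ at such points, and forces $\Phi$ to take distinct values at them.

Real points of $\partial D_t$ are zeros of $\Phi'$ by (9), so there are finitely many. Near each of them, $\{\operatorname{Im}\Phi=0\}$ is a finite star of analytic arcs. This proves the first two claims.

The map $\Phi$ is proper from $\Omega_+$ to the upper half-plane, so it maps each component of $\Omega_+$ onto that half-plane. Hence $\Omega_+$ is connected, and so is $\mathbb C\setminus\overline{D_t}$. Finally, $\varrho$ is subharmonic off $\operatorname{supp}\mu$, because the entries of $M(w,\bar w)$ are log-subharmonic. The last claim follows from the maximum principle. ∎

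For a real polynomial $f$, let $f^\sharp$ be the real polynomial with $f^\sharp(\Phi(w))-f(w)\to0$ at infinity. The map $f\mapsto f^\sharp$ is a bijection, since $\Phi(w)=w+O(1)$. As $\Phi$ is real on $\partial D_t$, the harmonic extension $V_f$ of $\operatorname{Im}f$ equals $\operatorname{Im}(f-f^\sharp\circ\Phi)$ outside $D_t$.

Work in the Hilbert space of functions with finite Dirichlet energy that are odd under conjugation. For $H$ in this space, Green's formula and the Cauchy–Riemann equations give
$$\int_{\mathbb C}\nabla H\cdot\nabla V_f=-\oint_{\partial D_t}H\,d(f^\sharp\circ\Phi). \tag{11}$$

Integration by parts and Cauchy's formula yield
$$\frac1{2\pi i}\oint f'(w')\log\frac{\Phi(w)-\Phi(w')}{w-w'}\,dw'=f(w)-f^\sharp(\Phi(w)).$$
Insert this in (8) and move the remaining contour to $\partial D_t$. By (11),
$$\mathcal K_t(g,f)=-\frac1{\pi i}\oint_{\partial D_t}g\,d(f^\sharp\circ\Phi)=\frac1\pi\int\nabla V_g\cdot\nabla V_f.$$
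In particular $\mathcal K_1=\mathcal K$, which completes the proof of Proposition 3.1.

Let $H$ be admissible in the definition of $I_t(\ell)$. We may take it odd. Cauchy's formula gives $\ell(f)=\frac1{2\pi i}\oint f\,du_\ell$, and $f$ may be replaced there by $f^\sharp\circ\Phi$. Therefore
$$\ell(f)=-\frac1{2\pi}\oint_{\partial D_t}\operatorname{Im}u_\ell\,d(f^\sharp\circ\Phi)=\frac1{2\pi}\int\nabla H\cdot\nabla V_f.$$
It follows that $\sup_f\ell(f)^2/\mathcal K_t(f)=\frac1{4\pi}\int|\nabla H_1|^2$, where $H_1$ is the projection of $H$ on the closed span of the $V_f$. This is at most $I_t(\ell)$.

Conversely, let $H_0=H-H_1$. By (11), $\oint H_0\,P(\Phi)\,d\Phi=0$ for every real polynomial $P$. By oddness, Lemma 6.2 and Weierstrass' theorem, the trace of $H_0$ on $\partial D_t$ vanishes. Outside $\overline{D_t}$, the function $H_0$ is harmonic with finite energy, so it vanishes there. Thus $H_0\in H_0^1(D_t)$, and $H_1$ is a limit of admissible functions. We have proved that
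$$I_t(\ell)=\sup_f\ell(f)^2/\mathcal K_t(f), \tag{12}$$
which contains Proposition 3.2. ∎

We record two consequences. The seminorm $\sqrt{I}$ is bounded by the Dirichlet norm of $\operatorname{Im}u_\ell$ cut off near $K$. So $I$ is continuous on every bounded set of measures $\nu$ for the weak topology, and these sets are compact. By Dini's theorem, the supremum $I^{(m)}(\ell)$ over polynomials of degree at most $m$ converges to $I(\ell)$ uniformly on these sets.

Similarly, $\sqrt{\mathcal K(f)}$ is bounded by a constant times the supremum of $|f|$ on any fixed neighborhood of $\overline D$.

### 6.4 The Fisher information

This subsection proves the following statement. It concerns arbitrary sequences, so it holds uniformly over the neighborhoods $\mathcal N_n(r)$.

**Proposition 6.3.** *Suppose that all $\lambda_k$ lie in $K$ and that their distribution converges to $\mu$. Let $\sum_k|h_k|\le r$ and $\ell_n(f)=\sum_k2h_k\sigma_kf'(\lambda_k)$. Let $\mathcal I_n$ be the Fisher information of the singular values of $Y$ in the submodel $\sigma+\tau h$ at $\tau=0$. Then $\mathcal I_n-I(\ell_n)\to0$.*

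We have $\mathcal I_n=\sup_T(h\cdot\nabla F)^2/\operatorname{Var}T$, where the supremum is over spectral statistics and the gradient is in $\sigma$. The first lemma below represents $h\cdot\nabla F$ as a covariance with a trace polynomial. The second removes the part of this polynomial that spectral statistics cannot detect.

**Lemma 6.4.** *There is $\beta<1$ with the following property. For $t\in(\beta,1]$ and $\epsilon>0$, there are uniformly bounded trace polynomials $\Xi_k$ such that, for large $n$, all $k\le q$ and all spectral statistics $T$,*
$$\Big|\frac{\partial F}{\partial\sigma_k}-\operatorname{Cov}\big(T,M_t^{\Xi_k}\big)\Big|\le\epsilon\sqrt{v_T(t)}.$$

*Proof.* Fix $k$ and put $\vartheta=\sigma_k$. Let $\phi(z)=2zf'(z^2)$, with $f$ from Theorem 2.1, so that $\partial F/\partial\sigma_k=\phi(\vartheta)$.

For a path $\mathsf p$, let $[\mathsf p]$ be the integral in (2). If $\mathsf p$ is not a cycle, the integrand is even in $z$, and $[\mathsf p]=0$. By (6),
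$$p^{-j}\sum_{|\mathsf p|=j}[\mathsf p]^2\le2j\,t^{-j}v_T(t). \tag{13}$$
We expand $\phi(\vartheta)$ in the quantities $[\mathsf p]$, in the manner of Newton's interpolation formula.

*Step 1: choice of weights.* Let $\omega$ be a positive diagonal matrix whose entries $\omega_e$ depend only on the type $e$ of the port. Write $\bar e$ for the opposite type. For $\delta>0$ and a set $S$ of sites, define
$$\Gamma=\big[(\vartheta-\mathcal B)\,\omega\,(\vartheta-\mathcal B)+\delta\big]^{-1},\qquad N_e^S=\frac1p\sum_a\Gamma_{aa},$$
where the sum is over the ports $a$ of type $e$ whose site is not in $S$. The matrix $\Gamma$ is block diagonal over sites. We claim that $(\omega,\delta)$ can be chosen so that
$$N_e^S\,\omega_{\bar e}\ge1/\beta>1 \tag{14}$$
for both types, for large $n$, and whenever $|S|\le\log^2p+2$.

Let $n\to\infty$ and then $\delta\downarrow0$, with $\theta=\vartheta^2\in K$ held fixed.

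- If $\theta\in\operatorname{supp}\mu$, take $\omega=1$. The limit of $N_e^S$ is then at least the left-hand side of (A).
- Otherwise $\theta>0$. With $m_j=m_j(\theta,\theta)$, the two products in (14) converge to
$$m_1+\Big(\theta m_0+\frac{1-\gamma}\theta\Big)\frac{\omega_{\rm col}}{\omega_{\rm row}}\qquad\text{and}\qquad m_1+\theta m_0\frac{\omega_{\rm row}}{\omega_{\rm col}}.$$
 Both equal $\varrho(\theta)>1$ for a suitable ratio $\omega_{\rm row}/\omega_{\rm col}$.

For fixed $(\omega,\delta)$, the convergence in $n$ is uniform in $\vartheta$ and the limit is continuous. By compactness of $K$, finitely many pairs $(\omega,\delta)$ and one $\beta<1$ suffice. This proves the claim.

*Step 2: the expansion.* For $a$ of type $e$, set
$$\kappa_{ab}=\Gamma_{ab}/N_e^S,\qquad c_{ab}=\big(\Gamma(\vartheta-\mathcal B)\big)_{ab}/N_e^S.$$
These weights are bounded. Since $(\vartheta-\mathcal B)G=\mathrm{Id}-(z-\vartheta)G$ and $G$ is symmetric,
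$$1=\frac1p\sum_{a,b}c_{ab}G_{ab}(z)+(z-\vartheta)\frac1p\sum_{a,b}\kappa_{ab}G_{ab}(z). \tag{15}$$
Here $a$ ranges over the ports of type $e$ outside $S$, and $b$ over the ports of the same site as $a$. Also $\Gamma(\vartheta-\mathcal B)\omega(\vartheta-\mathcal B)\Gamma\preceq\Gamma$, so (14) gives
$$\frac1p\sum_{a,b}\omega_b\,c_{ab}^2\le\frac1{N_e^S}\le\beta\,\omega_{\bar e}. \tag{16}$$

Start from $\phi(\vartheta)=\frac1{2\pi i}\oint\phi(z)(z-\vartheta)^{-1}dz$. Multiply the integrand by (15), with $S=\{k\}$ and $e$ the row type. The second term cancels the pole at $\vartheta$. In the first term, multiply by (15) again, after adding the new site to $S$ and taking $e$ opposite to the type of $b$.

After $J=\lceil\log^2p\rceil$ steps, write $(z-\vartheta)^{-1}=\sum_bG_{ab}(z)$, where $a$ is the port of site $k$ with the required type. We obtain
$$\phi(\vartheta)=\sum_{j=1}^Jp^{-j}\sum_{|\mathsf p|=j}\mathsf w_{\mathsf p}[\mathsf p]\ +\ p^{-J}\sum_{|\mathsf p|=J+1}\mathsf w'_{\mathsf p}[\mathsf p].$$
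In the first sum, $\mathsf w_{\mathsf p}$ is a product of $j-1$ weights $c$ and one weight $\kappa$. In the second, the path ends at site $k$ and $\mathsf w'_{\mathsf p}$ is a product of $J$ weights $c$.

Iterating (16) gives $p^{-j}\sum\mathsf w_{\mathsf p}^2\le C\beta^j$ and $p^{-J}\sum\mathsf w_{\mathsf p}'^2\le C\beta^J$. By (13) and Cauchy–Schwarz, the $j$th term is at most $C\sqrt{j(\beta/t)^jv_T(t)}$. The remainder is at most $C\sqrt{pJ(\beta/t)^Jv_T(t)}$. So, for a fixed $j_0$ and large $n$, the terms $j\le j_0$ approximate $\phi(\vartheta)$ within $\frac\epsilon2\sqrt{v_T(t)}$.

*Step 3: the trace polynomial.* In these terms, replace $N_e^S$ by $N_e^\emptyset$. This costs $O(p^{-1})\sqrt{v_T(t)}$, and $c$ and $\kappa$ become fixed bounded block-diagonal matrices. With $\Pi$ the projection on row ports, put
$$\Xi_k(W)=\sum_{j\le j_0}t^{-j}\operatorname{tr}\big(\Pi\,(c\,\mathcal W)^{j-1}\kappa\,\mathcal W\big).$$
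For a monomial $W^\alpha$, the martingale $M_t^{W^\alpha}$ is a Hermite polynomial whose covariance with $T$ is $(t/p)^{|\alpha|}\partial_\alpha F(B)$. The monomials of $\Xi_k$ that have distinct sites, all different from $k$, therefore reproduce the terms $j\le j_0$.

There are $O(p^{j-1})$ other monomials of degree $j$, with bounded coefficients. By orthogonality, their contribution to $M_t^{\Xi_k}$ has variance $O(1/p)$. The lemma follows. ∎

For an odd function $\phi$, let $\phi(X_t)$ be the matrix obtained by applying $\phi$ to the singular values of $X_t$.

**Lemma 6.5.** *Let $t<1$, and let $T$ be a spectral statistic with variance at most one. Let $\xi_t$ be the gradient of $\mathbb E[T\mid X_t]$ as a function of $X_t$. Let $R$ be a random matrix such that $\|R\|_\infty$ has bounded moments. Suppose that, for every odd polynomial $\phi$,*
$$p^{-1}|\langle\phi(X_t),R\rangle|\le\epsilon\,p^{-1/2}\|\phi(X_t)\|_2+o_P(1). \tag{17}$$
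*Then $\limsup p^{-1}\mathbb E\langle\xi_t,R\rangle\le\epsilon(1-t)^{-1/2}$.*

*Proof.* Let $\mathsf H$ be the Hessian of $\mathbb E[T\mid X_t]$. By (5), $v_T$ is a power series with nonnegative coefficients and $v_T(1)\le1$. Hence
$$p^{-1}\mathbb E\|\xi_t\|_2^2=v_T'(t)\le\frac1{1-t},\qquad p^{-2}\mathbb E\|\mathsf H\|_2^2=v_T''(t)\le\frac2{(1-t)^2}. \tag{18}$$

Write the singular value decomposition $X_t=\sum_iy_iu_iv_i^T$. By invariance, $\xi_t=\sum_id_iu_iv_i^T$, and the numbers $(d_i\mp d_j)/(y_i\mp y_j)$, $i<j$, are eigenvalues of $\mathsf H$ on mutually orthogonal directions. Put $r_i=u_i^TRv_i$. Extend $y,d,r$ to the indices $-1,\dots,-q$ by oddness. The sums below run over all $2q$ indices.

For a fixed $L$, we have $\max_i|y_i|\le L$ with probability tending to one. We work on this event. Fix $\eta\in(0,1)$ and let $\psi_l(y)=(1-|y/\eta-l|)_+$ for $l\in\mathbb Z$. These functions form a partition of unity. Put
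$$N_l=\sum_i\psi_l(y_i),\qquad\bar d_l=N_l^{-1}\sum_i\psi_l(y_i)d_i.$$
Call $l$ *dense* if $N_l\ge\eta^{3/2}p$, and let $\phi=\sum_{l\text{ dense}}\bar d_l\psi_l$. This function is odd, and $\|\phi(X_t)\|_2\le\|\xi_t\|_2$ by Jensen's inequality.

By Weierstrass' theorem, (17) extends to continuous odd functions. It holds uniformly on bounded subsets of a finite-dimensional space of such functions. Since $\max_{l\text{ dense}}|\bar d_l|=O_P(1)$, it applies to our random $\phi$.

It remains to bound $\sum_ir_i(d_i-\phi(y_i))$. We have
$$d_i-\phi(y_i)=\sum_{l\text{ dense}}\psi_l(y_i)(d_i-\bar d_l)+\sum_{l\text{ not dense}}\psi_l(y_i)d_i.$$
The squared Euclidean norm of the first part is at most
$$\sum_{l\text{ dense}}\frac1{2N_l}\sum_{i,j}\psi_l(y_i)\psi_l(y_j)(d_i-d_j)^2\ \le\ \frac C{\eta^{3/2}p}\big(\eta^2\|\mathsf H\|_2^2+\|\xi_t\|_2^2\big).$$
The last term accounts for the pairs $j=-i$. By (18), the expectation of this bound is at most $C_t\eta^{1/2}p+O(1)$.

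The values of $l$ that are not dense have total weight $\sum N_l\le C\eta^{1/2}p$. So the second part contributes at most $C\|R\|_\infty\|\xi_t\|_2\,\eta^{1/4}\sqrt p$.

The variables $p^{-1}\langle\xi_t,R\rangle$ are uniformly integrable, so we may take expectations. This gives
$$\limsup p^{-1}\mathbb E\langle\xi_t,R\rangle\le\epsilon(1-t)^{-1/2}+C_t\eta^{1/4}.$$
Let $\eta\to0$. ∎

*Proof of Proposition 6.3.* Passing to subsequences, we may assume that the measures defining $\ell_n$ converge weakly, with limit functional $\ell$. Then $I(\ell_n)\to I(\ell)$. Taking $T=U_f$ and using Propositions 3.1 and 3.2 gives $\liminf\mathcal I_n\ge I(\ell)$.

For the converse, fix $t<1$ close to $1$ and $\epsilon>0$. By (12), $\ell$ has a Riesz representer for $\mathcal K_t$. Projecting it on polynomials of high degree gives $f$ such that
$$\mathcal K_t(f)\le I_t(\ell),\qquad|\ell(g)-\mathcal K_t(f,g)|\le\epsilon\sqrt{\mathcal K_t(g)}\quad\text{for all polynomials }g.$$
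Apply Lemma 6.4 with accuracy $\epsilon/r$, and set
$$Z_u=\sum_kh_kM_u^{\Xi_k}-M_u^f,\qquad dZ_u=\langle\zeta_u,dW_u\rangle,\qquad R=\int_0^t\zeta_u\,du.$$
For a spectral statistic $T$, the gradient $\xi_u$ is a martingale. Itô's isometry therefore gives
$$\operatorname{Cov}(T,Z_t)=p^{-1}\mathbb E\langle\xi_t,R\rangle. \tag{19}$$

We check (17). Take $T=U_g$, whose gradient we denote by $\xi_t^g$. By Lemma 6.4 and the choice of $f$,
$$|\operatorname{Cov}(U_g,Z_t)|\le2\epsilon\sqrt{\mathcal K_t(g)}+o(1)\le2\epsilon\big(p^{-1}\mathbb E\|\xi_t^g\|_2^2\big)^{1/2}+o(1),$$
where we used $v_T(t)\le v_T'(t)$.

The matrix $\xi_t^g$ is an odd polynomial in $X_t$ of degree $2\deg g-1$. Its leading coefficient is deterministic, and by Lemma 6.1 its other coefficients concentrate around bounded means. By triangularity, every odd polynomial $\phi$ satisfies $\mathbb E\|\phi(X_t)-\xi_t^g\|_\infty^2\to0$ for some $g$ with bounded degree and coefficients.

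Lemma 6.1 also shows that $\|R\|_\infty$ has bounded moments, and that $p^{-1}\langle\phi(X_t),R\rangle$ and $p^{-1}\|\phi(X_t)\|_2^2$ concentrate. So (17) holds with $2\epsilon$ in place of $\epsilon$.

Now let $T$ be any spectral statistic with variance one. By Lemma 6.4, (19) and Lemma 6.5,
$$h\cdot\nabla F\le\operatorname{Cov}(T,M_t^f)+\operatorname{Cov}(T,Z_t)+\epsilon\le\sqrt{I_t(\ell)}+2\epsilon(1-t)^{-1/2}+\epsilon+o(1).$$
Let $\epsilon\to0$, then let $t\uparrow1$ using (10). This gives $\limsup\mathcal I_n\le I(\ell)$. ∎

### 6.5 Proof of Theorem 3.3 and Corollary 3.4

Let $h=\sigma'-\sigma$. For $\tau\in[0,1]$, write $\mathbb P_\tau$ for the law at $\sigma+\tau h$, and $S_\tau$ for the score. Let $\dot\ell_\tau(g)$ be the derivative of $L_g$ along this path. Let $f_\tau$ be the representer of $\dot\ell_\tau$ for $\mathcal K$ among polynomials of degree at most $m$ without constant term. Set
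$$Z_\tau=U_{f_\tau}-\mathbb E_\tau U_{f_\tau},\qquad e_\tau=S_\tau-Z_\tau.$$
Since $U_g$ is unbiased, $\mathbb E_\tau[S_\tau Z_\tau]=\dot\ell_\tau(f_\tau)$. Propositions 3.1 and 6.3 then give, uniformly in $\tau$,
$$\mathbb E_\tau e_\tau^2=I(\dot\ell_\tau)-I^{(m)}(\dot\ell_\tau)+o(1).$$
Given $\epsilon>0$, this is at most $\epsilon^2$ for large $m$ and then large $n$.

We must integrate these errors under a single law. Let $Q_\tau=\int_0^\tau e_u\,du$ and $\varphi(\tau)=\mathbb E_\tau\min(|Q_\tau|,1)$. For every $\Lambda>0$ and almost every $\tau$,
$$\varphi'(\tau)\le\mathbb E_\tau|e_\tau|+\mathbb E_\tau\big[\min(|Q_\tau|,1)\,|S_\tau|\big]\le2\epsilon+\Lambda\varphi(\tau)+\mathbb E_\tau\big[|Z_\tau|\mathbf 1_{|Z_\tau|>\Lambda}\big].$$
The variables $Z_\tau$ are asymptotically normal, uniformly in $\tau$, with limiting variances bounded independently of $m$. So the last term is at most $Ce^{-c\Lambda^2}+o(1)$. Gronwall's lemma gives
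$$\varphi(1)\le e^\Lambda\big(2\epsilon+Ce^{-c\Lambda^2}+o(1)\big).$$
This is arbitrarily small if we choose $\Lambda$ large and then $\epsilon$ small. Hence $Q_1$ is negligible under $\mathbb P_1$. Reversing the path shows that it is also negligible under $\mathbb P_0$.

Finally, $\log(d\mathbb P_1/d\mathbb P_0)=\int_0^1Z_\tau\,d\tau+Q_1$ and $\int_0^1f_\tau\,d\tau=f_{n,m}$. Moreover,
$$\int_0^1(\mathbb E_\tau-\mathbb E_0)U_{f_\tau}\,d\tau=\int_0^1\!\!\int_0^\tau\mathcal K(f_u,f_\tau)\,du\,d\tau=\tfrac12\mathcal K(f_{n,m})=\tfrac12I^{(m)}(\ell_n).$$
Since $I^{(m)}\to I$ uniformly, the expansion follows. Proposition 3.1 gives the limit law, and Le Cam's first lemma, applied along subsequences, gives contiguity. ∎

Part (i) of Corollary 3.4 follows from the Neyman–Pearson lemma and Le Cam's third lemma.

For part (ii), Lemma 6.2 allows us to apply Runge's theorem. There are real polynomials that tend to $0$ uniformly near $\overline D$ and to $1$ at $\theta$. For these polynomials, $\mathcal K(f)\to0$, while the means of $U_f$ under the two hypotheses differ by an amount tending to $1$. Proposition 3.1 and a diagonal argument give a consistent test. ∎

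### 6.6 Proof of Theorem 4.1 and Corollary 4.2

**Lower bound.** Let $\ell(f)=\sum_{i\le l}c_if'(x_i)$, where the $x_i>0$ are interior points of $K$. Fix $\tau_0>0$ and a large integer $N$.

For each $i$, choose $N$ of the $\lambda_k$ in the interval of $K$ that contains $x_i$, using disjoint sets of indices. This is possible for large $n$ because the interval has positive $\mu$-mass. Move these eigenvalues to $x_i+\tau c_i/N$, where $|\tau|\le\tau_0$. The resulting one-parameter family lies in $\mathcal N_n(r)$ for large $r$. Draw the singular vectors from the Haar measures, so that the singular values of $Y$ are sufficient.

Let $n\to\infty$ and then $N\to\infty$. Uniformly in $\tau$, the derivative of $L_f$ tends to $\ell(f)$. By Proposition 6.3 and the continuity of $I$, the Fisher information tends to $I(\ell)$.

The van Trees inequality [10] bounds the Bayes risk below by the squared prior mean of this derivative, divided by the sum of the mean Fisher information and the information of the prior. A squared-cosine prior on $[-\tau_0,\tau_0]$ has information $\pi^2/\tau_0^2$. Letting $\tau_0\to\infty$, we get
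$$\mathcal R(f)\ge\sup_\ell\ell(f)^2/I(\ell), \tag{20}$$
where the supremum is over all functionals of the above form.

Let $\mathcal H$ be the completion for $\mathcal K$ of the real polynomials modulo constants. By Proposition 3.2, $I(\ell)$ is the squared norm of $\ell$ in $\mathcal H^*$. Since $\int_D|g'|^2\le\pi\mathcal K(g)$, each $g\in\mathcal H$ has a holomorphic derivative on $D$. This derivative determines $V_g$, and hence $g$.

By Lemma 6.2, every component of $D$ contains an interval of $K$. So the functionals in (20) separate the points of $\mathcal H$, and they are dense in $\mathcal H^*$. If the supremum in (20) is finite, there is therefore a unique $g\in\mathcal H$ with $g'=f'$ in the interior of $K$, and the supremum equals $\mathcal K(g)$. This proves (ii).

If $f$ is as in (i), Runge's theorem shows that $f\in\mathcal H$. Hence $\mathcal R(f)\ge\mathcal K(f)$.

**Upper bound.** For a real polynomial $P$, use the estimator $T=U_P+L_{f-P}(B)$. On $\mathcal N_n(r)$, its bias is at most $Cr\sup_K|f'-P'|$, and its variance converges uniformly to $\mathcal K(P)$. Let $P\to f$ uniformly near $\overline D$. This gives $\mathcal R(f)\le\mathcal K(f)$. If $f$ is a polynomial, take $P=f$. ∎

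*Proof of Corollary 4.2.* Suppose that $\varrho_0<1$. Then (A) implies $0\notin\operatorname{supp}\mu$. For $y\ge0$, the inequality $\sqrt{a+b}\le\sqrt a+\sqrt b$ gives
$$\varrho(-y)\le\gamma\int\frac{\mu(dx)}{x+y}+\Big(\gamma(1-\gamma)\int\frac{\mu(dx)}{(x+y)^2}\Big)^{1/2}\le\varrho_0<1.$$
So $\overline D$ does not meet $(-\infty,0]$, and Theorem 4.1(i) applies.

Suppose that $\varrho_0>1$, and let $x_0=\min\operatorname{supp}\mu$. The function $\varrho$ increases on $[0,x_0)$, so $[0,x_0]\subset D$. If $\mathcal R(f)$ were finite, Theorem 4.1(ii) and analytic continuation along this segment would make $x^{s/2-1}$ holomorphic at $0$. This is impossible when $s$ is not an even integer. ∎
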